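\documentclass[11pt]{amsart}

\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{problem}{Problem}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{assumption}{Standing Assumption}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bd}{\partial\Gamma}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diam}{diam}
\newcommand{\heading}[1]{\medskip \noindent {\bf #1 }\nopagebreak}

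\begin{document}

\title[Abstract Commensurators of Hyperbolic Groups]{Abstract Commensurators and Strong Rigidity of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-elementary hyperbolic group with no nontrivial finite normal subgroup. Suppose $\Gamma$ is not virtually a surface group and does not split over a finite or two-ended subgroup. We construct a locally compact group $G$, containing $\Gamma$ as a cocompact lattice, such that the abstract commensurator of $\Gamma$ is its commensurator in $G$. Every locally compact group containing $\Gamma$ as a cocompact lattice maps to $G$ with compact kernel, and every isomorphism between cocompact lattices of $G$ is inner. This extends Mostow's strong rigidity theorem from cocompact lattices of rank one to all such groups. The proof rests on a compactness theorem for stationary random quasi-isometries.
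\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A {\em commensuration} of a group $\Gamma$ is an isomorphism between two subgroups of finite index, considered up to restriction to smaller subgroups of finite index. The commensurations form a group $\Comm(\Gamma)$, the {\em abstract commensurator}. When $\Gamma$ lies in a group $G$, we write $\Comm_G(\Gamma)$ for the group of $g\in G$ such that $\Gamma\cap g\Gamma g^{-1}$ has finite index in $\Gamma$ and in $g\Gamma g^{-1}$.

The usual way to compute $\Comm(\Gamma)$ is to find one ambient group to which all commensurations extend. For lattices in semisimple Lie groups this is supplied by strong rigidity \cite{mostow, margulis}. For lattices in solvable groups, and for a large class of lattices in general Lie groups, Studenmund \cite{studenmund} uses an algebraic hull. In each case the ambient group is built from a Lie group that is given in advance. A word hyperbolic group comes with no such group, and we ask whether one can be constructed.

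\begin{problem}
Let $\Gamma$ be a hyperbolic group. Find a locally compact group $G$, containing $\Gamma$ as a lattice, such that $\Comm(\Gamma)=\Comm_G(\Gamma)$.
\end{problem}

\begin{assumption}
Hyperbolic groups are taken to be non-elementary and to have no nontrivial finite normal subgroup. The second condition says that the action on the boundary is faithful. It can always be arranged by dividing by the maximal finite normal subgroup.
\end{assumption}

Call $\Gamma$ {\em rigid} if it is not virtually a closed surface group and does not split over a finite or two-ended subgroup. Examples are hyperbolic groups with property (T), fundamental groups of closed negatively curved manifolds of dimension at least three, and hyperbolic groups whose boundary is a Sierpi\'nski carpet or a Menger curve. The last class includes random groups of density less than $1/2$ \cite{dgp}.

\heading{Non-rigid $\Gamma$:} The problem has no solution if $\Out(\Gamma)$ is infinite. Indeed, the normalizer of a finitely generated lattice with trivial centralizer is discrete, so it contains the lattice with finite index. This rules out free groups, surface groups, and groups with a Dehn twist of infinite order. The commensurators of free and surface groups are very large; see \cite{bartholdi, barnea, leboudec}.

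\heading{Rigid $\Gamma$:} Here the following was known.
\begin{itemize}
\item $\Out(\Gamma)$ is finite, by work of Paulin \cite{paulin} and Rips; see \cite{bestvinafeighn}. This applies to each subgroup of finite index. It gives little information about $\Comm(\Gamma)$, since the powers of a commensuration need not have a common domain.
\item Isomorphic subgroups of finite index have equal index, by Lazarovich \cite{lazarovich}. Also, $\Gamma$ is not a commensurated subgroup of infinite index in a hyperbolic group \cite{lmm}.
\item The problem is solved by Mostow's theorem for cocompact lattices of rank one, and Furman \cite{furman} classified the locally compact groups containing these as lattices. It is also solved for particular families whose quasi-isometries are classified, such as lattices in Fuchsian buildings \cite{bpbuildings, xie}.
\item There are structure theorems for a locally compact group that is given together with a lattice \cite{mms, bfsenvelopes}, and for the commensurations that preserve a given geometry \cite{hao}.
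\end{itemize}
Our main theorem solves the problem for every rigid hyperbolic group.

\begin{theorem}\label{main}
Let $\Gamma$ be a rigid hyperbolic group. There is a closed, locally compact subgroup $G=G_\Gamma$ of $\Homeo(\bd)$ which contains $\Gamma$ as a cocompact lattice and has the following properties.
\begin{enumerate}
\item Every commensuration of $\Gamma$ is conjugation by a unique element of $G$, so that
\[
\Comm(\Gamma)\cong \Comm_G(\Gamma).
\]
\item If $\Gamma$ is a cocompact lattice in a locally compact group $L$, then the identity of $\Gamma$ extends to a unique continuous homomorphism $L\to G$. Its kernel is compact, and its image is closed and cocompact.
\item Every isomorphism between two cocompact lattices of $G$ is conjugation by an element of $G$.
\end{enumerate}
\end{theorem}

In particular, commensurations have bounded distortion. There is a constant $C=C(\Gamma)$ such that every isomorphism between subgroups of finite index is at finite distance from a $(C,C)$-quasi-isometry of $\Gamma$. The theorem also gives a general form of the dichotomy between arithmetic and non-arithmetic lattices.

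\begin{theorem}\label{trichotomy}
Let $\Gamma$ be a rigid hyperbolic group. One of the following holds.
\begin{enumerate}
\item $\Gamma$ has finite index in $\Comm(\Gamma)$.
\item $\Gamma$ is a cocompact arithmetic lattice in the isometry group of a symmetric space of rank one.
\item $\Comm(\Gamma)$ acts faithfully, with infinite vertex stabilizers, on a connected locally finite graph on which $\Gamma$ acts properly and cocompactly.
\end{enumerate}
\end{theorem}

In the second case $\Comm(\Gamma)$ is the group of $\Q$-points of an algebraic group \cite[\S7]{studenmund}. The third case occurs for lattices in right-angled Fuchsian buildings \cite{haglund}.

\begin{remark}
The proof of Theorem \ref{main} uses neither Mostow's theorem nor the theory of actions on $\R$-trees. It recovers the finiteness of $\Out(\Gamma)$. It also recovers strong rigidity for cocompact lattices of rank one; see the end of \S\ref{commsection}.
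\end{remark}

The group $G_\Gamma$ controls more than the commensurability class of $\Gamma$. Say that a finitely generated group $\Lambda$ is {\em uniformly measure equivalent} to $\Gamma$ if the two groups have commuting, proper, cocompact actions on a locally compact second countable space that preserve a nonzero Radon measure; compare \cite{shalom}.

\begin{corollary}\label{ume}
If $\Lambda$ is uniformly measure equivalent to a rigid hyperbolic group $\Gamma$, then $\Lambda$ maps with finite kernel onto a cocompact lattice of $G_\Gamma$.
\end{corollary}

For lattices in $\mathrm{SO}(n,1)$ with $n\geq3$, Bader, Furman and Sauer \cite{bfsintegrable} proved a rigidity theorem of this kind under the weaker hypothesis of integrable measure equivalence.

\heading{Method:} Put $\G=\Homeo(\bd)$. A commensuration determines a finite orbit for the right action of $\Gamma$ on $\Gamma\backslash\G$. All of the statements above follow from the next one.

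\begin{theorem}\label{measures}
Let $\Gamma$ be a rigid hyperbolic group. There is a closed, locally compact subgroup $G\leq\G$, containing $\Gamma$ as a cocompact lattice, such that every compactly supported $\Gamma$-invariant probability measure on $\Gamma\backslash\G$ is supported on $\Gamma\backslash G$.
\end{theorem}

Such a measure is a stationary random quasi-isometry of $\Gamma$, with constants that depend on the measure. We show first that it can be chosen to stretch an edge by a bounded amount {\em on average}, with a bound that depends only on $\Gamma$. The main input is a linear isoperimetric inequality for cochains, which holds because no pair of points separates $\bd$. An energy estimate then shows that these measures form a tight family. Since they are closed under convolution, the closed group generated by their supports has an invariant measure of finite covolume. This forces it to be locally compact.

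\begin{remark}
Several ideas in the proof come from earlier work. Counting the centers of image triangles goes back to Delzant \cite{delzant} and is central in \cite{lazarovich}. We use a strongly hyperbolic metric where those papers use canonical representatives or bicombings. The energy estimate is a length--area argument in the setting of $\ell^p$-cohomology \cite{bpbesov}. The passage from convolution powers to an invariant measure is modeled on the Kawada--It\^o theorem \cite{kawadaito}, and local compactness then follows by an argument of Weil. The use of self-couplings to produce homomorphisms is due to Furman \cite{furmanme}.
\end{remark}

\heading{Outline:} In \S\ref{prelimsection} we collect facts about hyperbolic groups, and in \S\ref{couplingsection} we set up the invariant measures. The isoperimetric inequality is proved in \S\ref{cochainsection}, and the bound on average stretch in \S\ref{stretchsection}. We prove tightness in \S\ref{tightsection} and Theorem \ref{measures} in \S\ref{groupsection}. In \S\ref{commsection} we deduce Theorems \ref{main} and \ref{trichotomy} and Corollary \ref{ume}.

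\section{Notation and preliminaries}\label{prelimsection}

From now on $\Gamma$ is a rigid hyperbolic group. The letters $C$ and $c$ denote positive constants that depend only on $\Gamma$ and on choices made once and for all. They may change from line to line. Dependence on other parameters is shown by a subscript.

\subsection{Metrics}
Fix a finite symmetric generating set $\Sigma$. Edges, paths, geodesics and rays are taken in the Cayley graph, and are identified with their sequences of vertices. Write $\overline\Gamma=\Gamma\cup\bd$.

We measure distances in a better metric than the word metric. By Nica and \v{S}pakula \cite{nicaspakula}, there is a left-invariant, roughly geodesic metric $d$ on $\Gamma$, quasi-isometric to the word metric, whose Gromov product
\[
(p|q)_x=\tfrac12\bigl(d(x,p)+d(x,q)-d(p,q)\bigr)
\]
extends continuously to $p,q\in\overline\Gamma$ and satisfies
\begin{equation}\label{strong}
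e^{-(p|q)_x}\leq e^{-(p|p')_x}+e^{-(p'|q)_x}.
\end{equation}
A suitable multiple of a Green metric has these properties. Put $\rho_x(p,q)=e^{-(p|q)_x}$ for $p\neq q$, and $\rho_x(p,p)=0$. Then $\rho_x$ is a metric inducing the topology of $\overline\Gamma$. These metrics are permuted by $\Gamma$, and $\rho_{x'}\geq e^{-d(x,x')}\rho_x$. There is a constant $\delta$ such that every geodesic $[p,q]$ satisfies
\begin{equation}\label{product}
\bigl|(p|q)_x-d(x,[p,q])\bigr|\leq\delta .
\end{equation}
We use the standard fellow traveling properties of geodesics without comment.

A subset of $\bd$ is {\em $\tau$-separated at $x$} if its distinct points are at $\rho_x$-distance at least $\tau$. A {\em boundary triple} is an ordered triple of distinct points of $\bd$. The group $\Gamma$ acts properly and cocompactly on the space of boundary triples. The points at which a given triple is $\tau$-separated form a set of diameter at most $C_\tau$. Fix $\tau_0>0$ so that every boundary triple is $\tau_0$-separated at some point, and call each such point a {\em center} of the triple. Fix a boundary triple $T_0$ having $1\in\Gamma$ as a center. We will use the following observation.
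\begin{equation}\label{complete}
\parbox{0.85\textwidth}{If $T$ has center $x$, and $\rho_x(\xi,\xi')\geq\tau$ with $\tau\leq\tau_0/2$, then $\xi$, $\xi'$ and some point of $T$ form a triple that is $\tau$-separated at $x$.}
\end{equation}

\subsection{The boundary of a rigid group}
Rigidity is used only through the following theorem.

\begin{theorem}[\cite{bestvinamess, bowditch, swarup}]\label{bowditch}
A hyperbolic group is rigid if and only if its boundary is connected and remains connected when any one or two points are removed. In this case the boundary is locally path-connected.
\end{theorem}

\begin{lemma}\label{avoid}
For every $a>0$ there is $b\in(0,a)$ with the following property. Let $x\in\Gamma$ and $p,q\in\overline\Gamma$. Any two points of $\bd$ at $\rho_x$-distance at least $a$ from $\{p,q\}$ are joined by a path in $\bd$ that stays at $\rho_x$-distance at least $b$ from $\{p,q\}$.
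\end{lemma}

\begin{proof}
We may take $x=1$. For fixed $p,q$, the space $\bd\setminus\{p,q\}$ is connected and locally path-connected. So the compact set of boundary points at distance at least $a/2$ from $\{p,q\}$ lies in a path-connected set at positive distance from $\{p,q\}$. This set serves for all pairs near $(p,q)$, and $\overline\Gamma\times\overline\Gamma$ is compact.
\end{proof}

\subsection{Branch points of a finite set}
Let $S\subseteq\Gamma$ be finite and let $0<r<1$. Define $Z_r(S)$ to be the set of $x\in\Gamma$ for which there are $s_1,s_2,s_3\in S$, not necessarily distinct, with $e^{-(s_i|s_j)_x}\geq r$ for all $i\neq j$. Since $(s|s)_x=d(x,s)$, we have:
\begin{equation}\label{twocaps}
\parbox{0.85\textwidth}{If $x\notin Z_r(S)$, then $e^{-d(x,s)}<r$ for all $s\in S$, and $S$ is contained in the union of two $\rho_x$-balls of radius $r$.}
\end{equation}

A tree with $n$ leaves has fewer than $n$ branch points. The next lemma is the coarse form of this fact. It is a variant of the linear bound on well-separated pairs in \cite{callahan}.

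\begin{lemma}\label{branch}
$|Z_r(S)|\leq C_r|S|$.
\end{lemma}

\begin{proof}
In this proof all bounds may depend on $r$. We may assume that $S$ contains a point $o$. Let $x\in Z_r(S)$, with $s_1,s_2,s_3$ as in the definition. By \eqref{strong}, at most one index $i$ has $e^{-(o|s_i)_x}<r/2$. So there are $s,s'\in S$ for which $(o|s)_x$, $(o|s')_x$ and $(s|s')_x$ are bounded. If $s=s'$, then $x$ is at bounded distance from $S$, and there are at most $C_r|S|$ such points. For each remaining $x$ fix a pair $s\neq s'$ as above. Then $(s|s')_o$, $(x|s)_o$ and $(x|s')_o$ all equal $d(o,x)$ up to bounded error.

For $k\in\Z$, let $Y_k$ be the set of remaining points with $k\leq d(o,x)<k+1$. Choose $x_1,\dots,x_m\in Y_k$ at pairwise distance greater than a large constant, with $|Y_k|\leq C_rm$. Let $(s_j,s_j')$ be the pair of $x_j$. Points belonging to different pairs are at $\rho_o$-distance at least $e^{-k}$. Otherwise \eqref{strong} would give $(x_i|x_j)_o\geq k-C_r$ for some $i\neq j$, and $x_i,x_j$ would be at bounded distance. There is also a positive integer $l$, depending only on $r$, with
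\[
e^{-k-l}<\rho_o(s_j,s_j')<\tfrac1{10}e^{-k+l}.
\]

Let $N_k$ be the largest size of a subset of $S$ whose pairwise $\rho_o$-distances exceed $e^{-k}$. Take a subset realizing $N_{k-l}$. For each $j$, at most one of its points is within $\frac12e^{-k+l}$ of $s_j$. Delete these points and add all the $s_j$ and $s_j'$. The new set shows that $N_{k+l}\geq N_{k-l}+m$. Since $N_k$ is nondecreasing and at most $|S|$,
\[
\sum_k|Y_k|\leq C_r\sum_k(N_{k+l}-N_{k-l})\leq 2lC_r|S|. \qedhere
\]
\end{proof}

\section{Couplings}\label{couplingsection}

Give $\G=\Homeo(\bd)$ the topology of uniform convergence. It is a Polish group containing $\Gamma$ as a discrete subgroup. By the Arzel\`a--Ascoli theorem, a subset $B\subseteq\G$ is relatively compact if and only if both $B$ and $B^{-1}$ are equicontinuous.

\begin{definition}
A {\em coupling} is a compactly supported Borel probability measure $\mu$ on $\Gamma\backslash\G$ that is invariant under right translation by $\Gamma$. We write $\tilde\mu$ for its lift to $\G$, which is invariant under $\Gamma$ on both sides, and $K_\mu\subseteq\G$ for the support of $\tilde\mu$.
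\end{definition}

\begin{example}\label{commexample}
If $\phi\in\Comm_\G(\Gamma)$, then $\Gamma\backslash\Gamma\phi\Gamma$ is finite, and the uniform measure on it is a coupling.
\end{example}

\begin{example}\label{latticeexample}
Suppose $\Gamma$ is a cocompact lattice in a locally compact group $L$. By \cite[\S2]{ccmt}, $L$ acts continuously, properly and cocompactly by isometries on a proper geodesic space. This space is quasi-isometric to $\Gamma$, so the action on its boundary is a continuous homomorphism $\pi:L\to\G$ extending the inclusion of $\Gamma$. The image under $\pi$ of the invariant probability measure on $\Gamma\backslash L$ is a coupling.
\end{example}

\subsection{Quasi-isometries}
Let $\mu$ be a coupling. An {\em equivariant family} for $\mu$ is a Borel family of maps $f_\phi:\Gamma\to\Gamma$, indexed by $\phi\in K_\mu$, such that
\begin{equation}\label{equivariant}
f_{\gamma\phi\gamma'}(x)=\gamma f_\phi(\gamma'x)\qquad(\gamma,\gamma',x\in\Gamma).
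\end{equation}
The left action of $\Gamma$ on $\G$ is free and has a Borel fundamental domain. To define an equivariant family it is enough to choose $f_\phi(1)$ for $\phi$ in this domain. Hence, if a nonempty subset of $\Gamma$ is attached to each pair $(\phi,x)$ in a Borel and equivariant way, there is an equivariant family taking its values in these subsets.

In particular, there is an equivariant family $g_\phi$ such that $g_\phi(x)$ is a center of $\phi(xT_0)$.

\begin{lemma}\label{qi}
The maps $g_\phi$ are quasi-isometries, with constants that depend only on $K_\mu$, and $g_\phi$ has boundary map $\phi$. The quotient $K_\mu/\Gamma$ is compact.
\end{lemma}

\begin{proof}
In this proof all bounds may depend on $K_\mu$. Since $\Gamma\backslash K_\mu$ is compact, the elements $g_\phi(x)^{-1}\phi x$, for $\phi\in K_\mu$ and $x\in\Gamma$, lie in one compact subset of $\G$. It follows that the maps $g_\phi$ are uniformly Lipschitz. It also follows that if $T$ has center $x$, then the centers of $\phi T$ are at bounded distance from $g_\phi(x)$.

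Given $y\in\Gamma$, let $x$ be a center of $\phi^{-1}(yT_0)$. Then $g_\phi(x)$ is at bounded distance from $y$, so $y^{-1}\phi x$ lies in a fixed compact set. Taking $y=1$ shows that $K_\mu/\Gamma$ is compact. The first paragraph therefore applies to $K_\mu^{-1}$, and gives a Lipschitz coarse inverse of $g_\phi$.

Finally, if $x_n\to\xi$, then two of the three points of $x_nT_0$ tend to $\xi$. Their images tend to $\phi\xi$, and hence so does $g_\phi(x_n)$.
\end{proof}

\subsection{Operations on couplings}
If $\mu$ is a coupling, its right translate $\mu\psi$ depends only on the coset $\Gamma\psi$. So two couplings have a {\em convolution}
\[
\mu*\nu=\int\mu\psi\;d\nu(\Gamma\psi).
\]
This is a coupling, and $K_{\mu*\nu}\supseteq K_\mu K_\nu$.

The measure $\tilde\mu$ also descends to a measure $\mu'$ on $\G/\Gamma$. Its total mass $\kappa(\mu)$ is finite by Lemma \ref{qi}. Inversion in $\G$ carries $\kappa(\mu)^{-1}\mu'$ to a coupling $\check\mu$, and $K_{\check\mu}=K_\mu^{-1}$.

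We need two mass transport identities for nonnegative Borel functions on $K_\mu\times\Gamma\times\Gamma$. If $\Psi(\gamma\phi\gamma',x,x')=\Psi(\phi,\gamma'x,\gamma'x')$, then the invariance of $\mu$ gives
\begin{equation}\label{mtp1}
\int\sum_x\Psi(\phi,1,x)\,d\mu=\int\sum_x\Psi(\phi,x,1)\,d\mu .
\end{equation}
If $\Phi(\gamma\phi\gamma',x,\gamma y)=\Phi(\phi,\gamma'x,y)$, then
\begin{equation}\label{mtp2}
\int\sum_y\Phi(\phi,1,y)\,d\mu=\int\sum_x\Phi(\phi,x,1)\,d\mu',
\end{equation}
since both sides unfold to $\int_\G\Phi(\phi,1,1)\,d\tilde\mu$.

\section{An isoperimetric inequality for cochains}\label{cochainsection}

A {\em cochain} is a symmetric function $P:\Gamma\times\Gamma\to\Z/2$ that vanishes on the diagonal. Its coboundary is
\[
dP(x,x',x'')=P(x,x')+P(x',x'')+P(x'',x).
\]

Fix an integer $\lambda$ with the following property. For every $x$ and $N$, two rays starting at $x$ or at neighbors of $x$, whose endpoints in $\bd$ are close enough, are within word distance $\lambda$ at each time $n\leq N$. A {\em small triangle} is a triple of points of $\Gamma$, not necessarily distinct, with pairwise word distances at most $\lambda+1$.

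Let $V(P)$ be the set of vertices of the small triangles that have a side on which $P\neq0$. Let $S(P)\subseteq V(P)$ be the set of vertices of the small triangles on which $dP\neq0$. We show that $P$ agrees with a coboundary away from a set whose size is linear in $|S(P)|$.

\begin{example}
No such bound holds in a surface group. Let $P$ count crossings with a long arc in the hyperbolic plane. Then $S(P)$ lies near the two ends of the arc. Adding the coboundary of a finitely supported function can move the arc, but cannot shorten it below the distance between its ends.
\end{example}

\begin{proposition}\label{cochain}
There is $r\in(0,1)$ with the following property. Let $P$ be a cochain with $V=V(P)$ finite, and put $Z=Z_r(S(P))$. There is a function $A:\Gamma\to\Z/2$, supported within distance $\diam V+C$ of $V$, such that
\[
P(x,x')=A(x)+A(x')
\]
for every edge $\{x,x'\}$ disjoint from $Z$. Moreover $|Z|\leq C|S(P)|$.
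\end{proposition}

\begin{proof}
We first choose the constants. Take $\theta\geq1$ with $\rho_x\leq\theta\rho_{x'}$ whenever $x$ and $x'$ are adjacent. Take $a>0$ such that $\bd$ contains three points at pairwise $\rho_1$-distance greater than $4\theta a$. Let $b<a$ be given by Lemma \ref{avoid}. A vertex $s$ on a ray from $x$ to $\xi$ satisfies $\rho_x(s,\xi)\leq Ce^{-d(x,s)}$. We may therefore choose $r<b/2$ such that
\begin{equation}\label{miss}
\text{if $s$ lies on a ray from $x$ to $\xi$ and $e^{-d(x,s)}<r$, then $\rho_x(s,\xi)<b/2$.}
\end{equation}
The bound on $|Z|$ is Lemma \ref{branch}.

Write $S=S(P)$. For a ray $u=(u_n)$ put $P(u)=\sum_nP(u_n,u_{n+1})$, a finite sum. Let $u$ and $v$ be rays whose initial points are equal or adjacent, and suppose that $u$ misses $S$. If their endpoints are close enough, in terms of $u_0$ and $V$, then
\begin{equation}\label{ladder}
P(u)+P(v)=P(u_0,v_0).
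\end{equation}
To see this, take $N$ larger than the word distance from $u_0$ to every point of $V$, by at least two. The triples $(u_n,u_{n+1},v_{n+1})$ and $(u_n,v_n,v_{n+1})$ with $n<N$ are small triangles. Each has a vertex on $u$, so $dP$ vanishes on it. Summing over them gives \eqref{ladder}, because $P(u_N,v_N)=0$.

Let $x\notin Z$. Call $\xi\in\bd$ {\em clear for $x$} if $\rho_x(\xi,s)\geq a$ for all $s\in S$. By \eqref{twocaps} and the choice of $a$, some $\xi$ is at $\rho_x$-distance at least $\theta a$ from $S$. Such a point is clear for $x$, and for every neighbor of $x$ outside $Z$. Define
\[
A(x)=P(u),\qquad\text{where $u$ is a ray from $x$ to a point clear for $x$.}
\]

This does not depend on $u$. Indeed, $S$ lies in two $\rho_x$-balls of radius $r$, centered at points of $S$ if $S$ is nonempty. By Lemma \ref{avoid}, any two clear points are joined by a path in $\bd$ that stays at distance at least $b-r>b/2$ from $S$. By \eqref{twocaps} and \eqref{miss}, every ray from $x$ to a point of this path misses $S$. Now subdivide the path finely and apply \eqref{ladder} to consecutive rays.

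If $\{x,x'\}$ is an edge disjoint from $Z$, apply \eqref{ladder} to rays from $x$ and $x'$ to a point that is clear for both. This gives $P(x,x')=A(x)+A(x')$.

Put $A=0$ on $Z$. It remains to bound the support. Suppose $x\notin Z$ and $d(x,V)>\diam V+\log(1/r)$. Then $V$ has $\rho_x$-diameter less than $r$, so some $\xi\in\bd$ is at distance at least $a$ from $V$. This point is clear for $x$, and a ray from $x$ to $\xi$ misses $V$ by \eqref{miss}. Hence $A(x)=0$.
\end{proof}

\section{Couplings have bounded average stretch}\label{stretchsection}

The constants in Lemma \ref{qi} depend on the coupling. In this section we obtain a bound that does not.

\begin{proposition}\label{stretch}
Every coupling $\mu$ has an equivariant family $f_\phi$ such that $f_\phi$ is a quasi-isometry with boundary map $\phi$, and
\[
\int d\bigl(f_\phi(1),f_\phi(\sigma)\bigr)\,d\mu\leq C\qquad\text{for all }\sigma\in\Sigma.
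\]
\end{proposition}

\subsection{Cochains attached to points}
Put $I=[e^{-\delta}/4,\,e^{-\delta}/2]$. For $y\in\Gamma$ and $t\in I$, define a cochain $Q_{y,t}$ by
\[
Q_{y,t}(p,q)=1\quad\Longleftrightarrow\quad\rho_y(p,q)>t .
\]
It records whether a geodesic from $p$ to $q$ passes near $y$. If $p\neq q$, then $Q_{y,t}(p,q)=1$ for every vertex $y$ of such a geodesic, by \eqref{product}. Therefore
\begin{equation}\label{detect}
d(p,q)\leq C\int_I\#\{y: Q_{y,t}(p,q)=1\}\,dt .
\end{equation}

\begin{lemma}\label{threshold}
For all $p_1,p_2,p_3\in\Gamma$,
\[
\int_I\#\{y: dQ_{y,t}(p_1,p_2,p_3)\neq0\}\,dt\leq C.
\]
\end{lemma}

\begin{proof}
The coboundary vanishes if two of the points coincide, so assume they are distinct. Fix $y$, and let $a_1\geq a_2\geq a_3$ be the three numbers $\rho_y(p_i,p_j)$. An odd number of them exceed $t$ only if $t<a_3$ or $a_2\leq t<a_1$. Since $a_1-a_2\leq a_3$, these values of $t$ have measure at most $2a_3$. None of them lies in $I$ unless $a_1>e^{-\delta}/4$, and then $y$ is at bounded distance from a side of a geodesic triangle with vertices $p_1,p_2,p_3$.

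Let $z$ be a point at bounded distance from all three sides. Approximating $p_1,p_2,p_3,y$ by a tree gives $a_3\leq Ce^{-d(y,z)}$. For each $k$, at most $C$ points at bounded distance from the sides satisfy $k\leq d(y,z)<k+1$. So the integral is at most $C\sum_{k\geq0}e^{-k}$.
\end{proof}

\subsection{A weight of bounded mean}
Fix a coupling $\mu$, with the family $g_\phi$ of Lemma \ref{qi}. We write $g=g_\phi$ and mostly suppress $\phi$ from the notation. Define cochains
\[
P_{y,t}(x,x')=Q_{y,t}\bigl(g(x),g(x')\bigr).
\]
The image under $g$ of $V(P_{y,t})$ lies within distance $C_\mu$ of $y$, so $V(P_{y,t})$ has diameter at most $C_\mu$. Put $S_{y,t}=S(P_{y,t})$, and let $Z_{y,t}$ and $A_{y,t}$ be given by Proposition \ref{cochain}. The bound on the support of $A_{y,t}$ gives
\begin{equation}\label{ends}
\#\{y:A_{y,t}(x)\neq0\}\leq C_\mu\qquad\text{for all $x$ and $t$.}
\end{equation}
Define a weight on $\Gamma$ by
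\[
w_\phi(x)=1+\int_I\#\{y:x\in Z_{y,t}\}\,dt .
\]
It satisfies $w_{\gamma\phi\gamma'}(x)=w_\phi(\gamma'x)$.

\begin{lemma}\label{mean}
$\int w_\phi(x)\,d\mu\leq C$ for every $x\in\Gamma$.
\end{lemma}

\begin{proof}
By invariance we may take $x=1$. Apply \eqref{mtp1} to
\[
\Psi(\phi,x,x')=\int_I\ \sum_{y:\,S_{y,t}\neq\emptyset}\frac{\one[x\in Z_{y,t}]\;\one[x'\in S_{y,t}]}{|S_{y,t}|}\,dt .
\]
On one side, $\sum_x\Psi(\phi,1,x)=w_\phi(1)-1$. On the other, since $|Z_{y,t}|\leq C|S_{y,t}|$,
\[
\sum_x\Psi(\phi,x,1)\leq C\int_I\#\{y:1\in S_{y,t}\}\,dt .
\]
Only boundedly many small triangles have $1$ as a vertex. So the right side is at most $C$, by Lemma \ref{threshold} applied to their images under $g$.
\end{proof}

Let $x_0,\dots,x_n$ be any path, with $n\geq1$. We have
\[
P_{y,t}(x_0,x_n)=\sum_{i=0}^{n-1}P_{y,t}(x_i,x_{i+1})+\sum_{i=1}^{n-1}dP_{y,t}(x_0,x_i,x_{i+1}).
\]
If the path misses $Z_{y,t}$, the first sum equals $A_{y,t}(x_0)+A_{y,t}(x_n)$. So if the left side is nonzero, then the path meets $Z_{y,t}$, or $A_{y,t}$ is nonzero at an end of the path, or a term of the second sum is nonzero. Count the points $y$ of each kind and integrate over $t$. By \eqref{detect}, \eqref{ends} and Lemma \ref{threshold},
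\[
d\bigl(g(x_0),g(x_n)\bigr)\leq C_1\sum_{i=0}^nw_\phi(x_i)+M.
\]
Here $C_1$ depends only on $\Gamma$, while $M$ depends on $\mu$. Let $d_\phi$ be the path metric on $\Gamma$ in which the edge $\{x,x'\}$ has length $C_1(w_\phi(x)+w_\phi(x'))$. We have shown that
\begin{equation}\label{almost}
d\bigl(g(x),g(x')\bigr)\leq d_\phi(x,x')+M\qquad\text{for all }x,x'\in\Gamma.
\end{equation}

\subsection{Removing the additive constant}

\begin{proof}[Proof of Proposition \ref{stretch}]
For $x,y\in\Gamma$ put
\[
h_x(y)=\sup_{x'\in\Gamma}\bigl(d(y,g(x'))-d_\phi(x,x')\bigr).
\]
By \eqref{almost}, $d(y,g(x))\leq h_x(y)\leq d(y,g(x))+M$. So $h_x$ attains its minimum, and only at points within $M$ of $g(x)$. Choose an equivariant family such that $f_\phi(x)$ minimizes $h_x$. Then $f_\phi$ is a quasi-isometry with boundary map $\phi$.

We claim that if $y_0$ minimizes $h_x$, then
\begin{equation}\label{vshape}
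h_x(y)\geq h_x(y_0)+d(y_0,y)-C\qquad\text{for all }y\in\Gamma.
\end{equation}
Put $k=2\delta+4$. We may assume $d(y_0,y)>k$. Take $z$ on a geodesic $[y_0,y]$ with $k\leq d(y_0,z)\leq C$. There is $x'$ such that $p=g(x')$ satisfies
\[
d(z,p)-d_\phi(x,x')\geq h_x(z)-1\geq h_x(y_0)-1\geq d(y_0,p)-d_\phi(x,x')-1.
\]
Thus $(y_0|p)_z\geq(k-1)/2>\delta+1$. Since $(y_0|y)_z\leq\delta$, inequality \eqref{strong} gives $(p|y)_z\leq\delta+1$. Hence
\[
h_x(y)\geq d(y,p)-d_\phi(x,x')\geq d(y,z)+d(z,p)-d_\phi(x,x')-2\delta-2 .
\]
The right side is at least $d(y,z)+h_x(y_0)-2\delta-3$, which proves \eqref{vshape}.

Now apply \eqref{vshape} to $h_x$ at $f_\phi(x')$ and to $h_{x'}$ at $f_\phi(x)$, and add. Since $|h_x-h_{x'}|\leq d_\phi(x,x')$, we obtain
\[
d\bigl(f_\phi(x),f_\phi(x')\bigr)\leq d_\phi(x,x')+C.
\]
The proposition follows from Lemma \ref{mean}.
\end{proof}

\section{Tightness}\label{tightsection}

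The goal of this section is the following compactness theorem.

\begin{theorem}\label{tight}
For every $\epsilon>0$ there is a compact subset of $\Gamma\backslash\G$ that has measure at least $1-\epsilon$ for every coupling.
\end{theorem}

An average Lipschitz bound does not by itself control a map in every direction at infinity. The extra control comes from the connectedness of $\bd$.

For $\phi\in\G$, $y\in\Gamma$ and $\tau\leq\tau_0$, consider all boundary triples $T$ such that $\phi T$ is $\tau$-separated at $y$. Let $D_\tau(\phi,y)$ be the diameter of the set of their centers. Then
\[
D_\tau(\gamma\phi\gamma',\gamma y)=D_\tau(\phi,y).
\]

\subsection{The energy estimate}
At most $C(1+d(p,q))e^{Ck}$ points lie within distance $k$ of a geodesic $[p,q]$. By \eqref{product}, we can fix an exponent $\beta>1$ such that
\begin{equation}\label{exponent}
\sum_{y\in\Gamma}\rho_y(p,q)^\beta\leq C\bigl(1+d(p,q)\bigr)\qquad\text{for all }p,q\in\Gamma.
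\end{equation}
The {\em energy} of a map $f:\Gamma\to\Gamma$ at $y$ is
\[
E(f,y)=\sum_{x\in\Gamma}\sum_{\sigma\in\Sigma}\rho_y\bigl(f(x),f(x\sigma)\bigr)^\beta .
\]

\begin{lemma}\label{energy}
There is $\tau_1\in(0,\tau_0/4]$ with the following property. If $f$ is a quasi-isometry of $\Gamma$ with boundary map $\phi$, then for all $y\in\Gamma$ and $\tau\leq\tau_1$,
\[
1\leq D_\tau(\phi,y)\leq C_\tau E(f,y).
\]
\end{lemma}

\begin{proof}
Let $T_1,T_2$ be boundary triples whose images are $\tau$-separated at $y$. Let $x_1,x_2$ be centers of $T_1,T_2$, and put $R=d(x_1,x_2)$. Define a continuous height function $\eta:\overline\Gamma\to[0,R]$ by
\[
\eta(p)=(p|x_2)_{x_1}=R-(p|x_1)_{x_2}.
\]
Put $C_0=\log(2/\tau_0)$. Two points of $T_1$ have height at most $C_0$, and two points of $T_2$ have height at least $R-C_0$. Suppose that $R>2C_0$.

\heading{Step 1: (Two continua with separated images).}
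Let $b$ be given by Lemma \ref{avoid} for $a=\tau/2$. By local connectedness, $\bd$ is covered by at most $C_\tau$ compact connected sets of $\rho_y$-diameter less than $b/2$. The function $\eta$ maps their preimages under $\phi$ to intervals, and these intervals cover $[C_0,R-C_0]$. So one of the preimages, say $X_1$, has $\eta(X_1)\supseteq J$ for an interval
\[
J\subseteq[C_0,R-C_0],\qquad |J|\geq(R-2C_0)/C_\tau .
\]

Pick $p\in\phi X_1$. One of the two low points of $T_1$ has its image at $\rho_y$-distance at least $\tau/2$ from $p$. The same is true of one of the two high points of $T_2$. Join these two images by a path that stays at distance at least $b$ from $p$, and let $X_2$ be the preimage of this path. Then $\eta(X_2)\supseteq J$, and $\rho_y(\phi X_1,\phi X_2)\geq b/2$.

\heading{Step 2: (A family of rays).}
For $s\in J$ and $i=1,2$, choose a point $\xi_i(s)\in X_i$ of height $s$. Choose a vertex $z(s)$ of a geodesic $[x_1,x_2]$ with $|\eta(z(s))-s|\leq C$, and a ray from $z(s)$ to $\xi_i(s)$. All these choices can be made Borel in $s$. Let $v_{i,n}(s)$ be the $n$th vertex of the ray. We claim that
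\begin{equation}\label{height}
\bigl|\eta(v_{i,n}(s))-s\bigr|\leq Ce^{-cn}.
\end{equation}
Write $z=z(s)$, $\xi=\xi_i(s)$ and $v=v_{i,n}(s)$. For all $q\in\overline\Gamma$,
\begin{equation}\label{heightformula}
\eta(q)-\eta(z)=(q|x_2)_z-(q|x_1)_z .
\end{equation}
So $(\xi|x_1)_z$ and $(\xi|x_2)_z$ differ by a bounded amount. The smaller is bounded by \eqref{strong}, because $(x_1|x_2)_z\leq\delta$. Hence both are bounded. Again by \eqref{strong},
\[
\bigl|e^{-(v|x_j)_z}-e^{-(\xi|x_j)_z}\bigr|\leq e^{-(v|\xi)_z}\leq Ce^{-cn}\qquad(j=1,2).
\]
Taking logarithms and using \eqref{heightformula} gives \eqref{height} for $n$ larger than a constant. For smaller $n$ it holds because $\eta$ is $1$-Lipschitz on $\Gamma$.

\heading{Step 3: (Length and area).}
For an oriented edge $e=(x,x')$ put $\ell(e)=\rho_y(f(x),f(x'))$, so that $E(f,y)=\sum_e\ell(e)^\beta$. The two rays from $z(s)$ form a path from $\xi_1(s)$ to $\xi_2(s)$. By Step 1 and the triangle inequality, the sum of $\ell$ along this path is at least $b/2$.

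Let $m_{i,n}(e)$ be the Lebesgue measure of the set of $s\in J$ with $e=(v_{i,n}(s),v_{i,n+1}(s))$. Then $\sum_em_{i,n}(e)=|J|$, and $m_{i,n}(e)\leq Ce^{-cn}$ by \eqref{height}. Integrate over $s$ and apply H\"older's inequality for the measure $m_{i,n}$:
\begin{align*}
\frac b2|J|\leq\sum_{i,n}\sum_em_{i,n}(e)\ell(e)
&\leq\sum_{i,n}|J|^{1-1/\beta}\Bigl(\sum_em_{i,n}(e)\ell(e)^\beta\Bigr)^{1/\beta}\\
&\leq C|J|^{1-1/\beta}E(f,y)^{1/\beta}.
\end{align*}
Thus $|J|\leq C_\tau E(f,y)$. Since $T_1$, $T_2$ and their centers were arbitrary,
\begin{equation}\label{additive}
D_\tau(\phi,y)\leq 2C_0+C_\tau E(f,y).
\end{equation}

\heading{Step 4: (The lower bound).}
It remains to find $\tau_1$ such that $D_\tau(\phi,y)\geq2C_0+1$ for $\tau\leq\tau_1$, as the additive constant in \eqref{additive} can then be absorbed. Suppose $D_\tau(\phi,y)<2C_0+1$. Let $F\subseteq\bd$ be $\tau$-separated at $y$, with $|F|\geq3$. The centers of all triples in $\phi^{-1}F$ lie within $2C_0+1$ of one point, so $\phi^{-1}F$ is $\tau_0e^{-2C_0-1}$-separated at that point. By compactness of $\bd$, this bounds $|F|$ by a constant independent of $\tau$. Since $\bd$ is infinite, this is impossible for small $\tau$.
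\end{proof}

\begin{corollary}\label{moments}
For every coupling $\mu$ and every $\tau\leq\tau_1$,
\[
\int_{\G/\Gamma}D_\tau(\phi,1)\,d\mu'\leq C_\tau
\qquad\text{and}\qquad
\int_{\Gamma\backslash\G}D_\tau(\phi^{-1},1)\,d\mu\leq C_\tau .
\]
\end{corollary}

\begin{proof}
Let $f_\phi$ be as in Proposition \ref{stretch}. By \eqref{mtp2} and \eqref{exponent},
\[
\int E(f_\phi,1)\,d\mu'=\int\sum_{y\in\Gamma}\sum_{\sigma\in\Sigma}\rho_y\bigl(f_\phi(1),f_\phi(\sigma)\bigr)^\beta\,d\mu\leq C.
\]
Lemma \ref{energy} now gives the first inequality. Since $D_{\tau_1}\geq1$, it also gives $\kappa(\mu)\leq C$. The first inequality for $\check\mu$ says that the second integral is at most $C_\tau\kappa(\mu)$.
\end{proof}

\subsection{Proof of Theorem \ref{tight}}
The two estimates of Corollary \ref{moments} live on different quotients of $\G$. The next lemma lets us combine them. Let $\mathcal N$ be the set of $\phi\in\G$ such that $1$ is a center of $\phi T_0$. Then $\G=\Gamma\mathcal N$. For $R>0$ put
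\[
\mathcal N_R=\{\phi\in\mathcal N: D_{\tau_1}(\phi^{-1},1)\leq R\}.
\]

\begin{lemma}\label{multiplicity}
Each coset $\phi\Gamma$ meets $\mathcal N_R$ in at most $C_R$ points.
\end{lemma}

\begin{proof}
Suppose $\phi x\in\mathcal N_R$. This means that $1$ is a center of $\phi(xT_0)$ and $D_{\tau_1}(\phi^{-1},x)\leq R$. So if a triple is $\tau_1$-separated at $x$, then its image has a center within $R$ of $1$. By \eqref{complete},
\begin{equation}\label{nocollapse}
\rho_x(\xi,\xi')\geq\tau_1\quad\Longrightarrow\quad\rho_1(\phi\xi,\phi\xi')\geq\tau_0e^{-R}.
\end{equation}

Partition $\bd$ into finitely many cells of $\rho_1$-diameter less than $\tau_0e^{-R}$. Label each $x$ as above by the ordered triple of cells containing $\phi(xT_0)$. If $x$ and $x'$ have the same label, then by \eqref{nocollapse} each point of $x'T_0$ is within $\rho_x$-distance $\tau_1$ of the corresponding point of $xT_0$. Hence $x'T_0$ is $\tau_0/2$-separated at $x$, and $d(x,x')\leq C$.
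\end{proof}

\begin{proof}[Proof of Theorem \ref{tight}]
For $k\geq1$ put $\tau_k=\tau_1/k$. Given positive numbers $R,R_1,R_2,\dots$, let
\[
B=\{\phi\in\mathcal N_R: D_{\tau_k}(\phi,1)\leq R_k\text{ and }D_{\tau_k}(\phi^{-1},1)\leq R_k\text{ for all }k\geq1\}.
\]
Let $\phi\in B$ and suppose $\rho_1(\phi\xi,\phi\xi')\geq\tau_k$. By \eqref{complete}, the pair $\xi,\xi'$ lies in a triple whose image is $\tau_k$-separated at $1$. The image of $T_0$ is also $\tau_k$-separated at $1$. So the former triple has a center within $R_k$ of $1$, and $\rho_1(\xi,\xi')\geq\tau_0e^{-R_k}$. Thus $B$ is equicontinuous. The same argument applies to $B^{-1}$, with $\phi T_0$ in place of $T_0$. Hence $B$ is relatively compact.

Let $\mu$ be a coupling. Every coset in $\Gamma\backslash\G$ has a representative in $\mathcal N$. By Corollary \ref{moments} and Markov's inequality, the cosets that violate one of the conditions on $\phi^{-1}$ have measure at most $C/R+\sum_kC_{\tau_k}/R_k$. By Lemma \ref{multiplicity} and Corollary \ref{moments},
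\[
\tilde\mu\{\phi\in\mathcal N_R:D_{\tau_k}(\phi,1)>R_k\}\leq C_RC_{\tau_k}/R_k .
\]
So the complement of the image of $B$ in $\Gamma\backslash\G$ has measure at most
\[
\frac CR+(1+C_R)\sum_{k\geq1}\frac{C_{\tau_k}}{R_k}.
\]
Choose first $R$ and then the $R_k$ to make this less than $\epsilon$. The choices do not depend on $\mu$.
\end{proof}

\section{Construction of the ambient group}\label{groupsection}

\begin{proof}[Proof of Theorem \ref{measures}]
The union of the sets $K_\mu$, over all couplings $\mu$, contains $\Gamma$. It is closed under products and inverses by \S\ref{couplingsection}. Let $G$ be its closure. Then $G$ is a closed subgroup of $\G$, and every coupling is supported on $\Gamma\backslash G$. We must show that $G$ is locally compact and that $\Gamma\backslash G$ is compact.

\heading{Step 1: (An invariant measure).}
Since $G$ is separable, there are couplings $\mu_1,\mu_2,\dots$ such that $\mu=\sum_i2^{-i}\mu_i$ has support $\Gamma\backslash G$. Each convolution power $\mu^{*k}$ is a countable convex combination of couplings. By Theorem \ref{tight} and Prokhorov's theorem, a subsequence of the measures
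\[
m_n=\frac1n\sum_{k=1}^n\mu^{*k}
\]
converges weakly to a probability measure $m$ on $\Gamma\backslash G$. We claim that $m$ is invariant under right translation by $G$.

For a bounded continuous function $u$ on $\Gamma\backslash G$, put
\[
\Pi u(\psi)=\int u(\phi\psi)\,d\mu(\Gamma\phi).
\]
This is again a bounded continuous function on $\Gamma\backslash G$, because $\mu$ is $\Gamma$-invariant. We have $\Pi^ku(\psi)=\int u(\phi\psi)\,d\mu^{*k}(\Gamma\phi)$. Taking $\psi=1$ and averaging over $k$ gives
\begin{equation}\label{stationary}
\int\Pi u\,dm=\int u\,dm .
\end{equation}
Now fix $u$, and put $F(\psi)=\int u(\phi\psi)\,dm(\Gamma\phi)$. This function is bounded and continuous. It is the pointwise limit of $\frac1n\sum_{k=1}^n\Pi^ku$ along our subsequence. So it is defined on $\Gamma\backslash G$ and satisfies $\Pi F=F$. By \eqref{stationary} applied to $F^2$,
\[
\iint\bigl(F(\phi\psi)-F(\psi)\bigr)^2\,d\mu(\Gamma\phi)\,dm(\Gamma\psi)=\int\bigl(\Pi(F^2)-F^2\bigr)\,dm=0 .
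\]
Hence for some $\psi\in G$ we have $F(\phi\psi)=F(\psi)$ for $\mu$-almost every $\phi$. Since $F$ is continuous and $\mu$ has full support, $F$ is constant. As $u$ was arbitrary, $m$ is $G$-invariant.

\heading{Step 2: (Local compactness).}
Let $\tilde m$ be the lift of $m$ to $G$. It is right-invariant and nonzero. Since $G$ is separable, every nonempty open set has positive measure. For a compact set $\Theta$ of boundary triples, put
\[
B(\Theta)=\{\phi\in G:\phi T_0\in\Theta\}.
\]
As $\Gamma$ acts properly on triples, $B(\Theta)$ meets each coset $\Gamma\phi$ in a uniformly bounded number of points. So $\tilde m(B(\Theta))<\infty$.

Choose a compact neighborhood $\Theta$ of $T_0$ whose $\Gamma$-translates cover the space of triples, and a compact neighborhood $\Theta'$ of $\Theta$. Write $B=B(\Theta)$. Then $B$ is a neighborhood of the identity, and $G=\Gamma B$. Every sufficiently small identity neighborhood $U\subseteq G$ satisfies $U\Theta\subseteq\Theta'$, and hence $UB\subseteq B(\Theta')$. The sets $U\phi$ with $\phi\in B$ have the same positive measure and lie in a set of finite measure. A maximal disjoint family of them is therefore finite, and so
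\begin{equation}\label{cover}
B\subseteq U^{-1}U\phi_1\cup\dots\cup U^{-1}U\phi_n\qquad\text{for some }\phi_1,\dots,\phi_n\in B.
\end{equation}

Since $U$ is arbitrarily small, $B$ is totally bounded in the uniform metric, and hence equicontinuous. So $B\cap B^{-1}$ is a relatively compact neighborhood of the identity, and $G$ is locally compact. Taking $U$ compact in \eqref{cover} now shows that $B$ is relatively compact. As $G=\Gamma B$, the discrete subgroup $\Gamma$ is cocompact.
\end{proof}

\section{Commensurations of rigid hyperbolic groups}\label{commsection}

Let $G=G_\Gamma$ be the group of Theorem \ref{measures}. It acts properly and cocompactly on boundary triples, since its cocompact lattice $\Gamma$ does.

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $\alpha:\Gamma_1\to\Gamma_2$ be an isomorphism between subgroups of finite index. It is a quasi-isometry, and its boundary map $\phi$ satisfies $\phi\gamma\phi^{-1}=\alpha(\gamma)$ for all $\gamma\in\Gamma_1$. This condition determines $\phi$, because the attracting fixed points of elements of $\Gamma_1$ are dense in $\bd$. Hence $\Comm(\Gamma)\cong\Comm_\G(\Gamma)$. By Example \ref{commexample} and Theorem \ref{measures}, $\Comm_\G(\Gamma)$ is contained in $G$.

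(2) By Example \ref{latticeexample} and Theorem \ref{measures}, the homomorphism $\pi:L\to\G$ takes values in $G$. Write $L=\Gamma W$ with $W$ compact. Since $\pi$ is the identity on the discrete subgroup $\Gamma$, it is a proper map. So its kernel is compact and its image is closed. The image is cocompact because it contains $\Gamma$.

For uniqueness, let $\pi':L\to G$ be any continuous extension. Given $l\in L$ and a sequence $\gamma_n\to\xi$, write $l\gamma_n=\gamma_n'w_n$ with $\gamma_n'\in\Gamma$ and $w_n\in W$. The triple $\pi'(l)\gamma_nT_0=\gamma_n'\pi'(w_n)T_0$ has its centers at bounded distance from $\gamma_n'$. Thus $\pi'(l)\xi=\lim\gamma_n'$, which does not depend on $\pi'$.

(3) Let $\Gamma_1$ be a cocompact lattice in $G$. It acts properly and cocompactly on the space given by Example \ref{latticeexample} for $L=G$. So it is a hyperbolic group with boundary $\bd$, and it acts faithfully there. It is rigid by Theorem \ref{bowditch}. Part (2) for $\Gamma_1$ shows that $G$ is a cocompact subgroup of $G_{\Gamma_1}$. Then $\Gamma$ is a cocompact lattice in $G_{\Gamma_1}$, and part (2) for $\Gamma$ gives $G_{\Gamma_1}=G$.

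An isomorphism from $\Gamma_1$ to another cocompact lattice $\Gamma_2\leq G$ is conjugation by its boundary map $\phi\in\G$. Translate the invariant probability measure on $\Gamma_1\backslash G$ on the right by $\phi$. The result has compact support $\Gamma_1\backslash G\phi$. It is $\Gamma_1$-invariant, because $\phi\Gamma_1\phi^{-1}\leq G$. Theorem \ref{measures} for $\Gamma_1$ now gives $\phi\in G_{\Gamma_1}=G$.
\end{proof}

The invariant measure on $\Gamma\backslash G$ is itself a coupling. Applying Lemma \ref{qi} to it gives the uniform quasi-isometry constants stated after Theorem \ref{main}.

To prove Theorem \ref{trichotomy} we use the following consequence of the solution of Hilbert's fifth problem.

\begin{theorem}[\cite{mms}; see also {\cite[\S5]{ccmt}}]\label{alternative}
Let $L$ be a non-amenable locally compact group with no nontrivial compact normal subgroup. Suppose $L$ acts continuously, properly and cocompactly by isometries on a proper geodesic hyperbolic space. Then either $L$ is totally disconnected, or $L$ is an open subgroup of $\Isom(X)$ for a rank one symmetric space $X$ of noncompact type.
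\end{theorem}

\begin{proof}[Proof of Theorem \ref{trichotomy}]
The group $G$ acts as in Theorem \ref{alternative}, by Example \ref{latticeexample}. It is non-amenable because $\Gamma$ is. A compact normal subgroup moves all points of the hyperbolic space a bounded distance, so it acts trivially on $\bd$ and is trivial. Thus Theorem \ref{alternative} applies to $G$.

Identify $\Comm(\Gamma)$ with $\Comm_G(\Gamma)$. If this subgroup is discrete, then it contains the lattice $\Gamma$ with finite index. Suppose it is not discrete. If $G$ is open in $\Isom(X)$, then $\Gamma$ is arithmetic by the commensurator criterion of Margulis \cite[Chapter IX]{margulis}.

Otherwise $G$ is totally disconnected and compactly generated. It then acts vertex-transitively, with compact open stabilizers, on a connected locally finite graph. The kernel of this action is compact and normal, hence trivial. The lattice $\Gamma$ acts properly and cocompactly. Since $\Comm(\Gamma)$ is not discrete, it has infinite intersection with each vertex stabilizer.
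\end{proof}

\begin{proof}[Proof of Corollary \ref{ume}]
Let $\Omega$ be the space on which the two groups act, with $\Lambda$ on the left and $\Gamma$ on the right. Choose a compact set $W$ with $\Lambda W=\Omega$. For $\omega\in\Omega$ choose $q_\omega:\Gamma\to\Lambda$ with $\omega\gamma\in q_\omega(\gamma)W$. By Gromov's criterion \cite[\S2]{shalom}, these maps are quasi-isometries with uniform constants. Let $b(\omega):\bd\to\partial\Lambda$ be the boundary map of $q_\omega$. The map $b$ is equivariant for both groups. It is continuous, since on any given finite set the maps $q_\omega$ for nearby $\omega$ differ by a uniformly bounded amount.

Pick $\omega_0$ in the support of the invariant measure, and use $b(\omega_0)$ to identify $\partial\Lambda$ with $\bd$. Then $\Lambda$ maps with finite kernel onto a subgroup $\Lambda'\leq\G$, and $b(\omega_0)=1$. The map $b$ pushes the normalized measure on $\Lambda\backslash\Omega$ to a compactly supported, $\Gamma$-invariant probability measure $\nu$ on $\Lambda'\backslash\G$. In the same way, $\omega\mapsto b(\omega)^{-1}$ gives a compactly supported, $\Lambda'$-invariant probability measure $\check\nu$ on $\Gamma\backslash\G$. So
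\[
\int\check\nu\psi\;d\nu(\Lambda'\psi)
\]
is a coupling, and its lifted support contains $\Lambda'$. By Theorem \ref{measures}, $\Lambda'\leq G$. Both groups act properly and cocompactly on boundary triples, so $\Lambda'$ is a cocompact lattice in $G$.
\end{proof}

\begin{remark}
Let $\Gamma$ be a cocompact lattice in $\Isom(X)$, where $X$ is a rank one symmetric space of noncompact type and of dimension at least three. Then $\bd$ is a sphere of dimension at least two, so $\Gamma$ is rigid. By Theorem \ref{main}, $G_\Gamma$ contains $\Isom(X)$. By Theorem \ref{alternative}, it is therefore open in $\Isom(X')$ for some rank one symmetric space $X'$. The Lie algebra of $\Isom(X)$ is normalized by $\Gamma$, so it is the whole Lie algebra of $\Isom(X')$ by the Borel density theorem. Hence $X'=X$ up to scale, and $G_\Gamma=\Isom(X)$. Since $G_\Gamma$ depends only on the abstract group $\Gamma$, this is Mostow's strong rigidity theorem for these lattices.
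\end{remark}

\end{document}
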